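# TERRITORIES AND VORONOÏ CELLS IN COMPETING GROWTH MODELS: A STRONG SHAPE THEOREM

Claude

*Autonomous unpublished manuscript*

Several infections start at mutual distances of order $R$ and compete for space by first passage percolation. We prove that, almost surely, each territory agrees with the Voronoï cell of its source at every point where the deterministic arrival times are not within $o(R)$ of a tie. This holds in all dimensions for the model of Deijfen, Häggström and Bagley, and on $\mathbb Z^2$ under the usual first moment assumption. On $\mathbb Z^d$, $d\ge3$, it holds under a weak smoothness assumption and fails for some laws. We also prove that, for nonconstant passage times, the limit shape on $\mathbb Z^d$ has no vertex. It is therefore not a polytope, and any number of infections can coexist, in every dimension.

## 1. Introduction and statement of the main results.

1.1. *Introduction.* We consider the lattice model of Häggström and Pemantle [12] and the continuum model of Deijfen, Häggström and Bagley [8]. In both, finitely many infections travel through one random environment, and a point belongs to the infection that reaches it first. Passage times are asymptotic to a norm $N$, so the territories of distant sources ought to resemble their Voronoï cells for $N$. The shape theorem does not give this: far from the sources, its error exceeds the lead of one infection over another.

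Gouéré [11] proved, for both models, that with high probability each territory has *upper* relative density close to 1 in its cell. This still allows a territory to almost vanish along a sequence of scales, and it does not decide the type of any given remote point. He presented it as a weak form of the expected statement. A strong form had been obtained by Pimentel [18] for an isotropic planar model. Here we prove a strong form for the two models of [11]. It is almost sure, it covers all points at once, and it yields the *lower* density.

On the lattice, the question is tied to the regularity of $N$. In the plane, Damron and Hanson [5, 6] studied differences of passage times in a fixed direction, assuming differentiability. Differentiability was recently proved by OpenAI [17] for Gamma weights on $\mathbb Z^2$. Janjigian, Rassoul-Agha and Seppäläinen [14] adapted that proof to planar last passage percolation with general weights. We extend the differentiability theorem of [17] to all nonconstant laws considered in [11] and, in its optimal form, to all dimensions.

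After fixing notation, we state the results for each model. We then state an abstract theorem and describe the proofs.

1.2. *Some notation.* Throughout, $d\ge2$. We write $\|\cdot\|$ for the Euclidean norm of vectors and of linear forms, $B_r$ for the closed Euclidean ball of radius $r$ about $0$, and $|\cdot|$ for Lebesgue measure. The point $\psi(x)\in\mathbb Z^d$ is defined by $x\in\psi(x)+[-1/2,1/2)^d$. We set
$$\underline{\rm dens}(A|D)=\liminf_{r\to\infty}\frac{|A\cap D\cap B_r|}{|D\cap B_r|},\qquad \underline{\rm dens}(A)=\underline{\rm dens}(A|\mathbb R^d).$$
The positive constants $c,C$ may change from line to line. Events indexed by $n$ hold *with overwhelming probability* (w.o.p.) if they fail with probability $O(n^{-j})$ for every $j$.

Fix distinct points $x_1,\dots,x_k\in\mathbb R^d$, $k\ge2$. Given a norm $N$ and a real $\delta$, let
$$V_i^\delta=\{z\in\mathbb R^d:\ \forall j\ne i,\ N(z-x_i)<N(z-x_j)-\delta\}.$$
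Thus $V_i=V_i^0$ is the Voronoï cell of $x_i$, and $RV_i$ is that of $Rx_i$ among $Rx_1,\dots,Rx_k$. Given passage times $T$, let
$$\Delta(x,y,z)=T(y,z)-T(x,z)-N(z-y)+N(z-x).$$

Let $\mathcal K$ be the set of linear forms $p\le N$, and let $\partial N(u)=\{p\in\mathcal K:p(u)=N(u)\}$. Put
$$\omega(s)=\sup\{\|p-q\|:\ p,q\in\mathcal K,\ \min(p(u),q(u))\ge1-s\text{ for some $u$ with }N(u)=1\}.$$
The norm is differentiable (away from $0$) if and only if $\omega(0+)=0$. We shall use the slightly stronger condition
$$\sum_{j\ge0}\omega\big(e^{-2^j}\big)<\infty.\tag{1}$$
It holds, for instance, if $\omega(s)\le(\log\log(1/s))^{-2}$ for small $s$. It allows flat faces.

1.3. *Model of Häggström and Pemantle.* The edges of $\mathbb Z^d$ carry i.i.d. nonnegative weights $\tau(e)$. The time $T(\gamma)$ of a path is the sum of its weights, and $T(x,y)$ is the infimum of the times of paths from $x$ to $y$. As in [11], we always assume that independent copies $\tau_1,\dots,\tau_{2d}$ of a weight satisfy
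$$E\min(\tau_1,\dots,\tau_{2d})<\infty,\qquad P(\tau_1=0)<p_c(d),\tag{2}$$
where $p_c(d)$ is the bond percolation threshold. There is then a norm $N$ such that [11, Section 3]
$$T(0,x)/N(x)\to1\quad\text{in $L^1$ as }\|x\|\to\infty.\tag{3}$$
The territory of the $i$th infection is
$$D_i(R)=\{z\in\mathbb Z^d:\ \forall j\ne i,\ T(\psi(Rx_i),z)<T(\psi(Rx_j),z)\}.$$

THEOREM 1.1. *Assume that $d=2$, or that $d\ge3$ and (1) holds. Let $\varepsilon>0$. Almost surely, for all large $R$ and all $i$:*

1. $(RV_i^{\varepsilon})\cap\mathbb Z^d\subset D_i(R)\subset RV_i^{-\varepsilon}$.
2. *If $\underline{\rm dens}(V_i)>0$, then $\underline{\rm dens}\big(D_i(R)+[-1/2,1/2)^d\,\big|\,RV_i\big)\ge1-\varepsilon$.*

Two is the only dimension in which item 1 holds for all laws.

PROPOSITION 1.1. *Let $d\ge3$, $k=2$, $x_1=0$ and $x_2=e_3$. There is a law satisfying (2) such that, for every integer $R\ge1$, with probability at least $1/2$, infinitely many points of $RV_1^{1/2}$ belong to $D_2(R)$.*

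REMARK. For $d\ge3$ we do not verify (1) for any law, and we leave open whether item 2 holds without it.

The planar case rests on the following theorem, which holds in every dimension.

THEOREM 1.2. *If the weights are not constant, then $\partial N(u)$ has dimension at most $d-2$ for every $u\ne0$. In other words, the unit ball of $N$ has no vertex. In particular, $N$ is differentiable when $d=2$.*

The law in Proposition 1.1 attains the bound $d-2$.

COROLLARY 1.1. *Let $d\ge2$ and assume that the weights are not constant. The unit ball of $N$ is not a polytope. For every $k$, there are $x_1,\dots,x_k$ such that the probability that all the $D_i(R)$ are infinite tends to $1$ as $R\to\infty$.*

Hoffman [13] proved that four infections can coexist in the plane. Nonpolygonal shapes and coexistence of any number of types were known for planar laws with a large atom at their minimum [3, 7], and follow from [17] for planar Gamma laws. We know of no such result for general laws.

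1.4. *Model of Deijfen, Häggström and Bagley.* Let $\nu$ be a probability measure on $(0,\infty)$ with a finite exponential moment. Consider a Poisson process on $\mathbb R^d\times\mathbb R_+\times(0,\infty)$ with intensity $dX\,dt\,\nu(d\varrho)$. Its points $(X,t,\varrho)$ are *outbursts*, with center $X$, delay $t$ and ball $X+B_\varrho$.

A *chain* is a finite sequence of distinct outbursts in which each center after the first lies in the preceding ball. Its time is the sum of its delays. Let $\widetilde T(A,z)$ be the infimum of the times of chains whose first center is in $A$ and whose last ball contains $z$, with $\widetilde T(A,z)=0$ for $z\in A$. Put $T(x,z)=\widetilde T(x+B_1,z)$ and
$$D_i(R)=\{z\in\mathbb R^d:\ \forall j\ne i,\ T(Rx_i,z)<T(Rx_j,z)\}.$$
Here $N=\mu\|\cdot\|$, where $\mu>0$ is the time constant [11, Theorem 4.1].

THEOREM 1.3. *Let $d\ge2$ and $\varepsilon(R)=R^{-1/100}$. Almost surely, for all large $R$ and all $i$,*
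$$RV_i^{\varepsilon(R)}\subset D_i(R)\subset RV_i^{-\varepsilon(R)}.$$
*If $\underline{\rm dens}(V_i)>0$, then $\underline{\rm dens}(D_i(R)|RV_i)\to1$ almost surely.*

1.5. *An abstract result and the ideas of the proofs.* The abstract result is deterministic. Let $\mathcal X\subset\mathbb R^d$, and let $T:\mathcal X^2\to\mathbb R_+$ vanish on the diagonal. Let $N$ be a norm. Let $h:\mathbb R^d\to\mathbb R_+$ be subadditive and bounded on $B_1$, with $h(x)/N(x)\to1$ as $\|x\|\to\infty$.

THEOREM 1.4. *Assume the following for all large $r$.*

1. *Each point of $B_r$ is within distance $r^{1/10}$ of $\mathcal X$.*
2. *If $x,y\in\mathcal X\cap B_{r^2}$ and $\|y-x\|\le r$, then $|T(x,y)-h(y-x)|\le r^{2/3}$.*
3. *For $x\in\mathcal X\cap B_r$, $z\in\mathcal X$ and $\varepsilon\in(0,1]$, there are points $m_0,\dots,m_J=z$ of $\mathcal X$ and reals $t_1,\dots,t_J\ge0$ such that $\|m_0-x\|\le1$, $T(x,m_0)=0$, $\sum t_j\le T(x,z)+\varepsilon$ and, for all $j\ge1$ and $y\in\mathcal X$,*
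$$T(y,m_j)\le T(y,m_{j-1})+t_j,\qquad\|m_j-m_{j-1}\|\le\max(r,\|m_{j-1}\|)^{1/10}.$$

*Then, for all large $R$ and all $x,y\in\mathcal X\cap B_R$,*
$$|T(x,y)-N(y-x)|\le CR^{4/5}.\tag{4}$$
*If $N$ is differentiable, then also*
$$\sup_{z\in\mathcal X}|\Delta(x,y,z)|\le CR^{32/35}+2R\sum_{j\ge0}\omega\big(R^{-(11/10)^j/40}\big).\tag{5}$$

Since $\omega$ is monotone, the right side of (5) is $o(R)$ under (1).

*Ideas of the proofs.*

- For (5), we move $z$ toward the sources along a geodesic, from distance $r$ to distance $r^{9/10}$, and repeat. This is a variant of Newman's straightness argument [16]. We follow the gradient of $N$ instead of the direction, so no curvature is needed.
- Theorem 1.2 starts from an idea of [17]. A path in a tube can rarely beat a supporting form of $N$ by a fraction of the width of the tube, because parallel copies of such paths could be joined to beat $N$. We prove this for paths with a free endpoint. An induction on the width then shows that, in the direction of a vertex, cheap paths would have to wander almost linearly. This contradicts (4). The change of measure used in [14, 17] is not needed.
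- In the plane we obtain no modulus for $\nabla N$. We confine geodesics between infinite geodesics instead, using the construction of [5].

## 2. Proof of the abstract result.

2.1. *Rate of convergence.* We prove (4) by a halving argument in the spirit of [20]. See [1] for sharper rates under stronger assumptions. Note that $N(v)\le h(v)\le C(1+\|v\|)$.

Let $n=\|v\|$ be large and $s=n^{3/5}$. Choose $x,z\in\mathcal X$ within $Cn^{1/10}$ of $0$ and $2v$, and apply assumption 3 with $r=n$ and $\varepsilon=1$. As $T(x,m_j)\le T(x,z)+1\le Cn$, assumption 2 places all the $m_j$ in $B_{Cn}$. The steps therefore have length at most $s/2$.

Extract a subsequence $y_0=m_0,\dots,y_L=z$ whose increments $v_i=y_i-y_{i-1}$ have norm at most $s$ and, except for the last, at least $s/2$. Then
$$\sum_iT(y_{i-1},y_i)\le T(x,z)+1\le h(2v)+Cn^{2/3}.$$
By assumption 2 with $r=s$, every term but the last is at least $cs$. Hence $L\le Cn^{2/5}$ and $\sum h(v_i)\le h(2v)+Cn^{4/5}$.

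Averaging over random signs gives a choice with $\|\sum\pm v_i\|\le s\sqrt L\le Cn^{4/5}$. The $v_i$ thus split into two groups, each with sum $v+O(n^{4/5})$. By subadditivity,
$$2h(v)\le h(2v)+C\|v\|^{4/5}.$$
Apply this to $2^jv$, divide by $2^{j+1}$ and sum over $j\ge0$. This gives $0\le h(v)-N(v)\le C\|v\|^{4/5}$, and (4) follows from assumption 2. □

2.2. *Descent through the scales.* We prove (5). Let $x,y\in\mathcal X\cap B_R$. If $\|z\|\le R^{8/7}$, then (4) suffices.

Otherwise, apply assumption 3 with $r=R$, and let $m=m_j$ be the first point of norm at least $\|z\|^{9/10}$. For large $R$ we have $R^{36/35}\le\|m\|\le\|z\|^{10/11}$. With $t=t_{j+1}+\dots+t_J$,
$$T(x,m)+t\le T(x,z)+\varepsilon,\qquad T(m,z)\le t,\qquad T(y,z)\le T(y,m)+t.$$
The first and third inequalities give
$$T(y,z)-T(x,z)\le T(y,m)-T(x,m)+\varepsilon.\tag{6}$$
Let $p=\nabla N(z-x)$. The first two inequalities and (4) give
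$$N(m-x)\le N(z-x)-N(z-m)+C\|z\|^{4/5}\le p(m-x)+C\|z\|^{4/5}.$$
Since $N(m-x)\ge c\|z\|^{9/10}$, it follows that
$$\|\nabla N(z-x)-\nabla N(m-x)\|\le\omega(C\|z\|^{-1/10})\le\omega(\|z\|^{-1/40}).\tag{7}$$

Repeat with $m$ in place of $z$ until $B_{R^{8/7}}$ is reached. This produces $z=z_L,\dots,z_0$ with $R^{36/35}\le\|z_0\|\le R^{8/7}$ and $\|z_j\|\ge R^{(11/10)^j}$. In particular, $L$ is bounded independently of $\varepsilon$.

Let $q=\nabla N(z_0-y)$. Since $q(z_0-x)\ge N(z_0-x)-CR$,
$$\|q-\nabla N(z_0-x)\|\le\omega(R^{-1/40}).\tag{8}$$
By (6), (4) and convexity,
$$T(y,z)-T(x,z)\le q(x-y)+CR^{32/35}+L\varepsilon,\qquad N(z-y)-N(z-x)\ge p(x-y).$$
By (7) and (8), $\|p-q\|$ is at most the sum in (5). Letting $\varepsilon\to0$ bounds $\Delta(x,y,z)$ from above. Exchanging $x$ and $y$ gives the lower bound. □

2.3. *A geometrical lemma.* The next lemma turns inclusions into density statements.

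LEMMA 2.1. *If $\underline{\rm dens}(V_i)>0$, then $\underline{\rm dens}(V_i^\varepsilon|V_i)\to1$ as $\varepsilon\downarrow0$.*

PROOF. By translation, assume $x_i=0$. By convexity, $N(t\theta-x_j)-N(t\theta)$ is nonincreasing in $t>0$. Hence $V_i^\delta$ has a density, equal to $|\Theta^\delta|/|B_1|$, where
$$\Theta^\delta=\{\theta\in B_1:\ t\theta\in V_i^\delta\text{ for all }t>0\}.$$
Let $\theta\in\Theta^0\setminus\bigcup_{\varepsilon>0}\Theta^\varepsilon$. For some $j$, the convex function $s\mapsto N(\theta-sx_j)-N(\theta)$ has right derivative $0$ at $0$ and is positive for $s>0$. Each line parallel to $x_j$ contains at most one such $\theta$. By Fubini's theorem, $|\Theta^\varepsilon|\uparrow|\Theta^0|$. □

## 3. Proof of Theorem 1.2 and Corollary 1.1.

3.1. *Basic estimates.* Fix $M$ such that $P(\tau\le M)$ is close to 1. Call an edge *open* if its weight is at most $M$, and let $\mathcal C$ be the infinite open cluster. We use three classical estimates.

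- Some path from $0$ of diameter at least $t$ avoids $\mathcal C$ with probability at most $Ce^{-ct}$. This is a Peierls estimate; see [15, Section 2].
- The probability that $0,y\in\mathcal C$ but no open path of at most $C\|y\|$ edges joins them is at most $Ce^{-c\|y\|}$ [2, Theorem 1.1].
- Some self-avoiding path from $0$ with $\ell$ edges has time less than $c\ell$ with probability at most $Ce^{-c\ell}$ [15, Proposition 5.8].

The last one implies that geodesics exist. Let $G_n$ be the event that:

(a) every path from $B_{n^2}$ of diameter at least $n^{1/20}$ meets $\mathcal C$;

(b) any $x,y\in\mathcal C\cap B_{n^2}$ are joined by an open path of at most $C(\|x-y\|+n^{1/20})$ edges;

(c) every self-avoiding path from $B_{n^2}$ with $\ell\ge n$ edges has time at least $c\ell$.

Then $G_n$ holds w.o.p., hence almost surely for all large $n$. For close pairs in (b), go through a third point of $\mathcal C$ at distance of order $n^{1/20}$.

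Let $x^*$ be a point of $\mathcal C$ nearest to $x\in\mathbb Z^d$, chosen in a translation covariant way. By (a) and (b), $T(0^*,e_i^*)$ has all moments.

For each edge $e$, fix $2d$ edge-disjoint paths of bounded length between its endpoints, and let $Y_e$ be the least of their times. By (2), $EY_e\le C$.

LEMMA 3.1. *We have $ET(0,0^*)<\infty$. Almost surely, the assumptions of Theorem 1.4 hold with $\mathcal X=\mathcal C$.*

PROOF. If all edges are open, then $0^*=0$. Otherwise, write
$$T(0,0^*)\le\sum_eY_e\mathbf 1\{\|0^*\|\ge\|e\|\},$$
where $\|e\|$ is the larger norm of the endpoints of $e$. Closing the edges that define $Y_e$ can only increase $\|0^*\|$, and makes the indicator independent of $Y_e$. It multiplies the mean of the indicator by at most a constant, because these edges are all closed with probability at least $c$. Each term therefore has mean at most $Ce^{-c\|e\|}$.

Put $h(y)=ET(0^*,\psi(y)^*)+C$, with $C$ large enough to make $h$ subadditive. By (3) and the first assertion, $h/N\to1$. Assumption 1 follows from (a). So does assumption 3, taking for the $m_j$ the successive visits of a geodesic to $\mathcal C$.

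For assumption 2, we apply Lemma A.1 to $F=T(0^*,y^*)$, where $y\in B_n$. In a configuration $\xi\in G_n$, a self-avoiding geodesic $\gamma$ for $F$ has at most $Cn$ edges. Let $\xi'\in G_n$ differ from $\xi$ on $j$ of them. Cut $\gamma$ at its visits to $\mathcal C(\xi')$. By (a), the pieces have diameter at most $Cn^{1/20}$. Use (b) in $\xi'$ to replace the pieces containing a modified edge, and to connect to the new endpoints. This gives
$$F(\xi')\le F(\xi)+C(j+1)n^{1/20}.$$
Thus $|F-EF|\le n^{5/8}$ w.o.p. A union bound and the Borel–Cantelli lemma give assumption 2. □

In particular, (4) holds on $\mathcal C$. Applying it to the first and last visits of a geodesic to $\mathcal C$, we get, almost surely for large $r$,
$$T(x,y)\ge N(y-x)-Cr^{4/5}\qquad\text{for all }x,y\in\mathbb Z^d\cap B_r.\tag{9}$$

3.2. *Paths in a tube.* Fix $u$ with $N(u)=1$. Let $|y|_u$ be the Euclidean distance from $y$ to $\mathbb Ru$, and let $\mathcal T(w)=\{y:|y|_u\le w\}$. The directional derivative of $N$ at $u$ is
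$$N'(y)=\lim_{L\to\infty}\big(N(Lu+y)-L\big)=\max_{q\in\partial N(u)}q(y)\le N(y).$$

LEMMA 3.2. *Let $\zeta\perp u$ be nonzero, let $q\in\partial N(u)$ satisfy $q(\zeta)=N'(\zeta)$, and let $\varepsilon>0$. The probability that $\mathcal T(w)$ contains a path $\gamma$ from $0$ to some point $b$ with $T(\gamma)\le q(b)-\varepsilon w$ tends to $0$ as $w\to\infty$.*

PROOF. Suppose that it exceeds $2\beta>0$ for arbitrarily large $w$, and put $\eta=\beta\varepsilon/20$. Normalize $\|\zeta\|=6$ and let $f(y)=y\cdot\zeta/6$, so that $|f|\le w$ on $\mathcal T(w)$. Choose $L$ such that $v=Lu+\zeta$ satisfies $q(v)>0$ and $N(v)<q(v)+\eta$. Note that $f(v)=6$.

*Moving along $v$ is almost free.* Let $T_r(y)$ be the passage time from $0$ to $y$ among paths within distance $r$ of $\mathbb R_+v$. Put
$$Z=T_r(\psi(wv))-q(\psi(wv)).$$
We claim that, for some $r$ and all large $w$,
$$EZ^+\le3\eta w.\tag{10}$$
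By (3), there is $s$ such that $ET(0,y)<s(q(v)+\eta)$ for the finitely many lattice points $y$ within $\sqrt d$ of $sv$. This remains true when paths are restricted to a large ball, by dominated convergence with a finite sum of $Y_e$ as dominating variable. Concatenating along the points $\psi(jsv)$ gives $EZ\le\eta w+O(1)$ for a suitable $r$. Moreover $EZ^-=o(w)$ by (3). This proves (10).

*One trial.* Choose a unit lattice vector $e$ and a positive integer $\ell$ with $\ell q(e)>r\|q\|$. Now fix a large $w$ for which the probability exceeds $2\beta$.

Call a path $\gamma$ from $0$ to $b$ *fast* if it lies in $\mathcal T(w)\cap B_\Lambda\cap\{q\le q(b)\}$ and $T(\gamma)\le q(b)-\varepsilon w$. Stopping a path at a maximum of $q$ preserves this inequality. Hence, for large $\Lambda$, a fast path exists with probability at least $2\beta$.

When one exists, let $b$ be the endpoint of a fast path with least $q(b)$, ties being broken in a fixed order. The event $\{b=x\}$ depends only on edges contained in $\{q\le q(x)\}$. Let $F$ be the event that $b$ exists and that the segment from $b$ to $b+\ell e$ has time at most $\varepsilon w/2$. Since $w$ is large, $P(F)\ge\beta$.

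Put $Y=b+\ell e$ on $F$, and $Y=0$ otherwise. Write $Z_y$ for $Z$ computed in the environment seen from $y$, and set
$$X=Y+\psi(wv),\qquad W=Z_Y^+-\tfrac12\varepsilon w\mathbf 1_F.$$
Then $T(0,X)\le q(X)+W$. By the choice of $\ell$, the variable $Z_{x+\ell e}$ is independent of $\{b=x\}$. Therefore $EZ_Y^+\le2EZ^+$, and
$$EW\le6\eta w-\beta\varepsilon w/2<0.$$

*Repeating the trial.* The vector $X$ is bounded, satisfies $f(X)>4w$, and depends only on edges in $\{f<2w\}$. The pair $(X,W)$ depends only on edges in $\{f>-2w\}$.

Let $S_0=0$ and $S_{j+1}=S_j+X_j$, where $(X_j,W_j)$ is $(X,W)$ computed in the environment seen from $S_j$. The event $\{S_j=x\}$ depends only on edges in $\{f<f(x)-2w\}$. Thus $W_j$ has the law of $W$, and
$$E[T(0,S_n)-q(S_n)]\le nEW.$$
But $\|S_n\|=O(n)$. So $(T(0,S_n)-q(S_n))/n$ is bounded below by a constant and, by (9), has nonnegative lower limit almost surely. Fatou's lemma gives $EW\ge0$, a contradiction. □

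Fix $A>0$. For $x\in\mathbb R^d$, let $H(x,w,\varepsilon)$ be the following event: every path $\gamma$ in $x+\mathcal T(w)$, from a point $a$ to a point $b$, with $a$ or $b$ in $x+B_{Aw}$, satisfies
$$T(\gamma)\ge N'(b-a)-\varepsilon w.$$

LEMMA 3.3. *For every $\varepsilon>0$, $P(H(x,w,\varepsilon))\to1$ as $w\to\infty$, uniformly in $x$.*

PROOF. After rounding $x$ and doubling $w$, we may assume $x=0$. Reflecting through $0$ and reversing paths preserves displacements, so it suffices to treat $a\in B_{Aw}$.

Letting $\zeta$ range over a fine net of the unit sphere of $u^\perp$, we get finitely many forms $q$ as in Lemma 3.2 such that $N'(y)\le\max_qq(y)+\varepsilon|y|_u/4$ for all $y$. A violating path then satisfies $T(\gamma)\le q(b-a)-\varepsilon w/2$ for one of them. In particular, its diameter is at least $c\varepsilon w$.

Cover $B_{Aw}$ by a bounded number of balls $y+B_{\eta w}$ with $y\in\mathbb Z^d$. With probability tending to 1, $G_{\lceil w\rceil}$ holds and each center $y$ is joined to $y^*$, inside its ball, in time at most $\eta w$.

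On this event, let a violating path start in the ball of center $y$. It meets $\mathcal C$ within $Cw^{1/20}$ of $a$. By (b), we can join $y$ to that point inside $y+B_{C\eta w}$ in time $C\eta w$. If $\eta$ is small, we obtain a path from $y$ to $b$ in $y+\mathcal T(3w)$ with time at most $q(b-y)-\varepsilon w/4$. Lemma 3.2 and a union bound over $(y,q)$ finish the proof. □

3.3. *Proof of Theorem 1.2.* Suppose that $\partial N(u)$ has dimension $d-1$, and let $p$ be in its relative interior. Then $N'\ge p+\alpha|\cdot|_u$ for some $\alpha>0$. After multiplying the weights by a constant and renormalizing $u$, we may assume
$$N\ge N'\ge p+|\cdot|_u.\tag{11}$$

Let $c_0=\|p\|$. For $w\ge1$ and $\ell>3c_0$, the cylinder with base point $x$, radius $w$ and length $\ell$ is
$$x+\{y:\ |y|_u\le w,\ 0<p(y)<\ell\}.$$
A *crossing* is a path $\gamma$ in it from $a$ to $b$, where $p(a-x)\le c_0$ and $p(b-x)\ge\ell-c_0$. Its *excess* is $T(\gamma)-\ell$. Since $|\cdot|_u+|p(\cdot)|$ is a norm, we can fix $A$ so that always $a\in x+B_{Aw}$ and $b\in x+\ell u+B_{Aw}$.

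If a cylinder is cut into consecutive shorter cylinders, every crossing contains a crossing of each of them. These crossings are disjoint, so their excesses add up to at most its own.

Let $\gamma'$ be a subpath, from $m$ to $m'$, of a crossing $\gamma$ starting at $a$. On $H(x,w,\varepsilon)\cap H(x+\ell u,w,\varepsilon)$, we can bound the times of the parts before $m$ and after $m'$. With (11), this gives
$$T(\gamma)-\ell\ge|m-a|_u+\big(T(\gamma')-p(m'-m)\big)-2\varepsilon w-2c_0.\tag{12}$$

Call $(w,\ell)$ *slow* if, for every cylinder of radius $w$ and length $\ell$, the probability of a crossing with excess at most $w$ is at most $1/2$.

*Step 1: for every large $w$, some $(w,\ell)$ is slow.* There is $\sigma$ with $P(\tau\ge\sigma)>0$ and $\sigma\|u\|_1>1$. This is clear for unbounded weights. For bounded nonconstant weights, it follows from $1=N(u)\le E\tau\,\|u\|_1$.

A crossing $\gamma'$, from $m$ to $m'$, of a cylinder of radius $w$ and length $\ell'$ has $m'-m=\ell'u+O(w)$. Fix $\ell'$ so large that $T(\gamma')-p(m'-m)\ge2w$ whenever all weights in that cylinder are at least $\sigma$.

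If $\ell$ is a large multiple of $\ell'$, then with probability at least $3/4$ one of the $\ell/\ell'$ consecutive pieces has all its weights at least $\sigma$. For large $w$, the two events used in (12), with $\varepsilon=1/4$, hold together with probability at least $3/4$. When all this occurs, every crossing has excess at least $3w/2-2c_0>w$.

*Step 2: increasing the radius.* In a tube of radius $Kw$, choose at most $C_dK^{d-1}$ lines parallel to $u$ so that each point of the tube is within $w/4$ of one of them. Fix integers $K,L$ with
$$2C_dK^d2^{-L}\le1/4,\qquad2L\le K^{1/10}.$$
We claim that, for large $w$, if $(w,\ell)$ is slow, then so is $(Kw,2KL\ell)$.

Consider such a large cylinder, with base point $x$, and put $\varepsilon=1/(10KL)$. If $w$ is large, then whatever $\ell$ is, the events $H(x+j\ell u,Kw,\varepsilon)$, $0\le j\le2KL$, hold together with probability at least $3/4$. Assume that they hold and that there is a crossing with excess at most $Kw$.

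Cut the cylinder into $2K$ sections of length $L\ell$. One section has a crossing $\gamma$ with excess at most $w/2$. Apply (12) with $\gamma'$ reduced to a vertex $m$ of $\gamma$. We get
$$|m-a|_u\le w/2+w/(5L)+2c_0\le3w/4.$$
So $\gamma$ stays within distance $w$ of one of the chosen lines. It contains crossings of $L$ consecutive cylinders of radius $w$ and length $\ell$ around that line. By the events $H$, each of these has excess at least $-w/(10L)-2c_0\ge-w/(2L)$. As the excesses add up to at most $w/2$, each is at most $w$.

For a given section and line, this has probability at most $2^{-L}$, by independence. There are at most $2C_dK^d$ choices, which proves the claim.

*Step 3: contradiction.* Steps 1 and 2 give slow pairs $(w,\ell)$ with $\ell\to\infty$ and $\ell\le Cw^{11/10}$. For these pairs, $\ell^{4/5}=o(w)$.

Consider a geodesic from $x=\psi(-\sqrt\ell\,u)^*$ to $z=\psi((\ell+\sqrt\ell)u)^*$. Almost surely for large $\ell$, it has time at most $\ell+C\ell^{4/5}$ and stays in $B_{C\ell}$. By (11) and (4), its vertices $m\in\mathcal C$ satisfy
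$$p(z-x)+|m-x|_u\le N(m-x)+N(z-m)\le\ell+C\ell^{4/5}.$$
By (a), the whole geodesic lies in $\mathcal T(C\ell^{4/5})$. It therefore contains a crossing, with excess $o(w)$, of the cylinder with base point $0$, radius $w$ and length $\ell$. This contradicts slowness. □

PROOF OF COROLLARY 1.1. A polytope has a vertex, so the unit ball is not a polytope. The norm $N$ is the supremum of its gradients at points of differentiability. There are therefore infinitely many such gradients.

Choose points of differentiability $x_1,\dots,x_k$ with $N(x_i)=1$ and distinct gradients. The norm is not identically 1 on $[x_i,x_j]$, since a supporting form at the midpoint would then be the gradient at both ends. By [11, Corollary 1.1], this property implies that the probability of coexistence tends to 1. □

## 4. Proof of Theorem 1.1 and Proposition 1.1.

We first adapt the construction of [5] to assumption (2). Paths are viewed as polygonal curves.

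LEMMA 4.1. *Let $p$ be an extreme point of $\mathcal K$ and let $\eta>0$. Almost surely, for all large $R$, each $x\in\mathcal C\cap B_R$ is the origin of an infinite self-avoiding geodesic whose points $m$ satisfy*
$$N(m)-p(m)\le CR+\eta\|m\|.$$
*Here $C$ depends only on $N$.*

PROOF. Let $\Pi_t=\{y\in\mathbb Z^d:p(y)\ge t\}$. Let $U$ be uniform on $[0,n]$ and independent of the weights, and put
$$\Phi_n(x,y)=T(x,\Pi_U)-T(y,\Pi_U).$$
Since $|\Phi_n|\le T$, the laws of $(\tau,\mathcal C,\Phi_n)$ are tight in the product topology. Let $(\tau,\mathcal C,\Phi)$ be a subsequential limit. It is stationary, because a translation only shifts $U$ by a constant. The function $\Phi$ is additive, and $|\Phi|\le T$.

Along a geodesic from $x$ to $\Pi_U$, each step $(a,b)$ satisfies $\Phi_n(a,b)=\tau(a,b)$. The existence of a self-avoiding path from $x$ with $j$ such steps is a closed condition, and its probability tends to 1. By König's lemma, every $x$ is thus the origin of an infinite self-avoiding path whose steps satisfy $\Phi(a,b)=\tau(a,b)$. This path is a geodesic, and $T(x,m)=\Phi(x,m)$ along it.

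By (3), (9) and Lemma 3.1, $\phi(t)=ET(0^*,\Pi_t)$ satisfies $\phi(t)/t\to1$. Hence
$$E\Phi_n(0^*,y^*)=\frac1n\int_0^n\big(\phi(t)-\phi(t-p(y))\big)\,dt\longrightarrow p(y).$$
These variables are dominated by $T(0^*,y^*)$, which has all moments. So $E\Phi(0^*,y^*)=p(y)$.

By Theorem A.1, $\Phi(0^*,y^*)=\tilde p(y)+o(\|y\|)$ for a random linear form $\tilde p$ with mean $p$. By (4), $\tilde p\in\mathcal K$. As $p$ is extreme, $\tilde p=p$.

For $x\in\mathcal C\cap B_R$ and $m\in\mathcal C$ on the path from $x$, the identity $T(x,m)=\Phi(x,m)$ now gives
$$N(m-x)=p(m-x)+o(R+\|m\|),$$
uniformly as $R\to\infty$. Property (a) extends this to the other points of the path. □

PROOF OF THEOREM 1.1. For constant weights, $T(x,y)=N(y-x)$ and item 1 is immediate. Otherwise, we first show that, almost surely,
$$\sup\{|\Delta(x,y,z)|:\ x,y\in\mathcal C\cap B_R,\ z\in\mathcal C\}=o(R).\tag{13}$$
Under (1), this follows from Lemma 3.1 and Theorem 1.4.

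Let $d=2$. By Theorem 1.2, $N$ is $C^1$ away from $0$. Thus every point of $\partial\mathcal K$ is extreme, and $\nabla N$ maps the unit circle continuously and monotonically onto $\partial\mathcal K$.

Fix $\delta>0$. Choose at least ten points $p_i$ in cyclic order, cutting $\partial\mathcal K$ into arcs of diameter at most $\delta$. Surround them by disjoint closed arcs. The preimages of these arcs under $\nabla N$ are disjoint sectors $\Sigma_i$, in the same cyclic order. By compactness, $N-p_i\ge2\eta\|\cdot\|$ outside $\Sigma_i$, for some $\eta>0$.

By Lemma 4.1, there is $A$ such that, almost surely for large $R$, every $x\in\mathcal C\cap B_R$ is the origin of infinite geodesics $\rho_i\subset\Sigma_i\cup B_{AR/2}$. Enlarge $A$ so that
$$|N(m-y)-N(m-x)-\nabla N(m)(x-y)|\le\delta R\tag{14}$$
whenever $x,y\in B_R$ and $\|m\|\ge AR$.

For $\|z\|\le2AR$, (4) gives $\Delta(x,y,z)=o(R)$. Let $\|z\|>2AR$, with $\nabla N(z)$ between $p_i$ and $p_{i+1}$. Let $\Sigma$ be the preimage of the arc from $p_{i-2}$ to $p_{i+3}$. To leave $\Sigma$ without meeting $B_{AR}$, a curve from $z$ must cross $\Sigma_{i-1}$ or $\Sigma_{i+2}$ from side to side. By planarity, it then meets $\rho_{i-1}\cup\rho_{i+2}$.

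Follow a geodesic from $z$ to $x$ until it first meets one of these two paths, and then follow that path back to $x$. The result is a geodesic which stays in $\Sigma$ until it enters $B_{AR}$. By (a), it has a vertex $m\in\mathcal C\cap\Sigma$ with $AR\le\|m\|\le2AR$. Then
$$T(y,z)-T(x,z)\le T(y,m)-T(x,m),\tag{15}$$
and $\|\nabla N(m)-\nabla N(z)\|\le5\delta$. By (14) and (4),
$$\Delta(x,y,z)\le\Delta(x,y,m)+12\delta R\le13\delta R$$
for large $R$. Exchanging $x$ and $y$ and letting $\delta\to0$ proves (13).

We now return to both cases and remove the restrictions to $\mathcal C$. For $z\in\mathbb Z^d$, let $m$ be the last vertex in $\mathcal C$ of a geodesic from $x$ to $z$. Then (15) holds and $\|m-z\|\le\max(R,\|z\|)^{1/10}$. Replacing $z$ by $m$ changes $N(z-y)-N(z-x)$ by $O(R^{1/5})$ if $\|z\|\le R^2$. Otherwise it changes it by $o(R)$, by uniform continuity of $\nabla N$ on the sphere. So (13) holds with $z$ ranging over $\mathbb Z^d$.

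Finally, $\psi(Rx_i)$ takes a bounded number of values for $R\in[n,n+1]$. Since $ET(0,0^*)<\infty$, the Borel–Cantelli lemma gives $T(\psi(Rx_i),\psi(Rx_i)^*)=o(R)$ almost surely. Therefore
$$\sup_{z\in\mathbb Z^d}|\Delta(\psi(Rx_i),\psi(Rx_j),z)|=o(R),$$
which gives item 1.

By item 1, for each $\delta>0$, the set $D_i(R)+[-1/2,1/2)^d$ contains $RV_i^{\delta}$ for large $R$. Item 2 follows from Lemma 2.1. □

PROOF OF PROPOSITION 1.1. We use a law of the type considered by Durrett and Liggett [10]. Let $\tau\ge1$ be integrable and unbounded. Take $P(\tau=1)$ so close to 1 that, for every $n$, an oriented path of edges of weight 1 joins $(0,0)$ to $(n,n)$ in $\mathbb Z^2$ with probability at least $1/2$. This is possible by the contour argument for oriented percolation [9].

Then $N\ge\|\cdot\|_1$, with equality at $z_n=n(e_1+e_2)$. Hence $z_n\in RV_1^{1/2}$. Also, $\partial N(z_1)$ contains $\{(1,1)\}\times[-1,1]^{d-2}$, so Theorem 1.2 is sharp.

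Let $A_n$ be the event that an oriented path of edges of weight 1 joins $Re_3$ to $z_n+Re_3$. Let $A_n'$ be the event that the edges of $[z_n,z_n+Re_3]$ have weight 1, and that all other edges incident to the points $z_n+je_3$, $0\le j<R$, have weight greater than $3R$.

The $A_n'$ are independent, have the same positive probability, and are independent of the family $(A_n)$. Thus, with probability at least $1/2$, $A_n\cap A_n'$ occurs for infinitely many $n\ge1$. For such $n$, $T(Re_3,z_n)\le2n+R$. A path from $0$ to $z_n$ must visit $z_n+Re_3$ or use an edge of weight greater than $3R$, so its time is at least $2n+2R$. Hence $z_n\in D_2(R)$. □

## 5. Proof of Theorem 1.3.

Put $\widetilde T(A,A')=\sup_{z\in A'}\widetilde T(A,z)$ and $\widehat T(x,y)=\widetilde T(x+B_1,y+B_1)$. By [11, Lemmas 4.1–4.3 and Theorem 4.1], $\widetilde T$ satisfies the triangle inequality on sets, and $h(y)=E\widehat T(0,y)$ is subadditive, locally bounded and asymptotic to $N(y)$.

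Let $\lambda=n^{1/(20d)}$. Call an outburst *small* if its radius is less than $1/\lambda$, and *large* otherwise.

LEMMA 5.1. *The event $G_n$ defined by the following conditions holds w.o.p.*

1. *Outbursts with center in $B_{n^2}$ and delay at most $n^2$ have radius at most $\lambda$.*
2. *For $x\in B_{n^2}$ and $s\le n^2$, $\widetilde T(x+B_{1/\lambda},x+B_s)\le C(s+\lambda^d)\log^2n$.*
3. *A chain of $\ell\ge\lambda$ outbursts starting in $B_{n^2}$ has time at least $c\ell$, and at least $c\ell\lambda^d$ if they are all small.*

PROOF. Item 1 follows from the tail of $\nu$.

For item 2, fix $\varrho_0$ with $\nu([\varrho_0,\infty))>0$. Tile space by cubes of diameter $1/\lambda$, and also by cubes of diameter $\varrho_0/2$. W.o.p., each cube meeting $B_{3n^2}$ contains the center of an outburst of radius at least $\varrho_0$, with delay at most $\lambda^d\log^2n$ for the first tiling and $\log^2n$ for the second. Start with a cube of the first tiling inside $x+B_{1/\lambda}$, and continue through adjacent cubes of the second.

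For item 3, let $\kappa=\int|B_\varrho|\,\nu(d\varrho)$. By the Mecke formula, the mean number of chains of $\ell$ outbursts starting in $B_{n^2}$ with time at most $t$ is $|B_{n^2}|\kappa^{\ell-1}t^\ell/\ell!$. For chains of small outbursts, the same expression with $\kappa=|B_{1/\lambda}|$ is an upper bound. At $t=\ell/(2e\kappa)$, it is at most $|B_{n^2}|\kappa^{-1}2^{-\ell}$. Sum over $\ell\ge\lambda$. □

LEMMA 5.2. *Almost surely, the assumptions of Theorem 1.4 hold with $\mathcal X=\mathbb R^d$.*

PROOF. Assumption 1 is trivial. Let $\theta=C\lambda^d\log^2n$ be the bound in item 2 of Lemma 5.1 for $s=20\lambda$.

*Structure of a nearly optimal chain.* Work on $G_n$. For $x,z\in B_n$, take a chain from $x+B_1$ to $z$ with time at most $T(x,z)+1\le Cn\log^2n$. If $z\in x+B_1$, take the empty chain. It has at most $Cn\log^2n$ outbursts. By induction along it, its radii are at most $\lambda$ and its centers lie in $B_{n^2/2}$.

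Cut the chain into blocks after each large outburst. The final block has only small outbursts and may be empty. Let $O_0=x+B_1$, and let $O_i$ be the ball of the $i$th large outburst.

No block contains $\lceil\lambda\rceil$ small outbursts. Otherwise, the balls of the first $\lceil\lambda\rceil$ of them would lie within $2\lambda$ of the center of the preceding $O_i$. They could then be covered from $O_i$ in time $\theta$, whereas the chain spends at least $c\lambda^{d+1}>\theta+1$ on them.

Consequently, all the centers of a block lie within $2\lambda$ of the center of the preceding $O_i$. Likewise, $z$ lies within $2\lambda$ of the center of the last $O_i$. In particular,
$$T(x,z)\le\widehat T(x,z)\le T(x,z)+1+\theta.\tag{16}$$

*Assumption 2.* We apply Lemma A.1 to $F=\widehat T(x,z)$. The coordinates are the sets of outbursts centered in the unit cubes of the integer grid. By item 2 of Lemma 5.1, $\widetilde T(B_1,B_2)$ has all moments, so $EF^2\le Cn^2$.

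Take a second configuration in $G_n$ that differs from the first on $j$ of the cubes containing a center of the chain. In this configuration, proceed from $O_0$ to the last $O_i$ as follows. From $O_i$, use the next block if none of its centers is in a modified cube. Otherwise, choose a modified cube containing one of them. Let $O_{i'}$ be the ball ending the last nonfinal block with a center in that cube. This ball lies within $20\lambda$ of the center of $O_i$, so it can be covered from $O_i$ in time $\theta$.

Each cube is chosen at most once. At the end, cover $z+B_1$ in time $\theta$. The new value of $F$ is at most $F+1+(j+1)\theta$, and Lemma A.1 applies.

Thus $|\widehat T(0,z)-h(z)|\le n^{5/8}$ for all $z\in\mathbb Z^d\cap B_n$, w.o.p. Almost surely for large $n$, this event and $G_n$ hold after translation by every lattice point of $B_{n^2}$. Rounding both endpoints changes $\widehat T$ by at most $2\theta$. Together with (16), this gives assumption 2, on taking $n=2\lceil r\rceil$.

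*Assumption 3.* Take a chain with time at most $T(x,z)+\varepsilon$. Let $m_0,\dots,m_{J-1}$ be its centers and $t_1,\dots,t_J$ its delays, and let $m_J=z$. Only the bound on the steps needs proof.

The mean number of outbursts with $\varrho>(\|X\|+t)^{1/20}$ is finite. Hence, for an almost surely finite $C'$, all outbursts satisfy $\varrho\le C'+(\|X\|+t)^{1/20}$. Let $\varrho$ be the radius of the outburst centered at $m_{j-1}$. Initial parts of the chain are optimal up to $\varepsilon$, so assumption 2 gives
$$t_j\le T(x,m_j)+1\le C(r+\|m_{j-1}\|+\varrho).$$
These two bounds imply $\varrho\le\max(r,\|m_{j-1}\|)^{1/10}$ for large $r$. □

PROOF OF THEOREM 1.3. For a Euclidean norm, $\omega(s)\le C\sqrt s$. By Lemma 5.2 and (5), almost surely,
$$\sup_{z\in\mathbb R^d}|\Delta(Rx_i,Rx_j,z)|=O(R^{79/80})=o(R^{99/100}).$$
This gives the inclusions. Lemma 2.1 gives the density statement. □

## APPENDIX

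We use the following ergodic theorem of Boivin and Derriennic [4].

THEOREM A.1. *Let $(\Phi(x,y))_{x,y\in\mathbb Z^d}$ be stationary, with $\Phi(x,y)+\Phi(y,z)=\Phi(x,z)$ and $E|\Phi(x,y)|^{d+1}<\infty$. There is a random linear form $\tilde p$ such that $E\tilde p(y)=E\Phi(0,y)$ and, almost surely, $\Phi(0,y)=\tilde p(y)+o(\|y\|)$.*

Both concentration estimates come from the next lemma.

LEMMA A.1. *For each $n$, let $F$ be a function of countably many independent coordinates, with $EF^2\le Cn^2$. Let $G_n$ hold w.o.p., and let $S$ be a finite set of coordinates. Suppose that for each $\xi\in G_n$ there is a set $I(\xi)\subset S$, of size at most $Cn\log^2n$, such that*
$$F(\xi')\le F(\xi)+n^{1/10}\big(1+\#\{i\in I(\xi):\xi_i\ne\xi_i'\}\big)\qquad\text{for all }\xi'\in G_n.$$
*Then $|F-EF|\le n^{5/8}$ w.o.p., uniformly over such $F$.*

PROOF. Merge the coordinates outside $S$ into one. Talagrand's inequality [19, Theorem 4.1.1] states that $P(A)P(d_A\ge t)\le e^{-t^2/4}$, where
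$$d_A(\xi)=\sup_{\|\alpha\|\le1}\ \inf_{\xi'\in A}\ \sum_i\alpha_i\mathbf 1\{\xi_i\ne\xi_i'\}.$$
Let $A=G_n\cap\{F\ge s+n^{5/8}/3\}$. On $G_n\cap\{F\le s\}$, taking $\alpha$ proportional to the indicator of $I(\xi)$ gives $d_A\ge cn^{1/40}/\log n$.

Choose first $s$, and then $s+n^{5/8}/3$, equal to a median of $F$. This shows that $F$ is within $n^{5/8}/3$ of the median w.o.p. By the Cauchy–Schwarz inequality, $EF$ is within $n^{5/8}/3+o(1)$ of the median. □

## REFERENCES

[1] Alexander, K. S. (1997). Approximation of subadditive functions and convergence rates in limiting-shape results. *Ann. Probab.* **25** 30–55.

[2] Antal, P. and Pisztora, A. (1996). On the chemical distance for supercritical Bernoulli percolation. *Ann. Probab.* **24** 1036–1048.

[3] Auffinger, A. and Damron, M. (2013). Differentiability at the edge of the percolation cone and related results in first-passage percolation. *Probab. Theory Related Fields* **156** 193–227.

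[4] Boivin, D. and Derriennic, Y. (1991). The ergodic theorem for additive cocycles of $\mathbb Z^d$ or $\mathbb R^d$. *Ergodic Theory Dynam. Systems* **11** 19–39.

[5] Damron, M. and Hanson, J. (2014). Busemann functions and infinite geodesics in two-dimensional first-passage percolation. *Comm. Math. Phys.* **325** 917–963.

[6] Damron, M. and Hanson, J. (2017). Bigeodesics in first-passage percolation. *Comm. Math. Phys.* **349** 753–776.

[7] Damron, M. and Hochman, M. (2013). Examples of nonpolygonal limit shapes in i.i.d. first-passage percolation and infinite coexistence in spatial growth models. *Ann. Appl. Probab.* **23** 1074–1085.

[8] Deijfen, M., Häggström, O. and Bagley, J. (2004). A stochastic model for competing growth on $\mathbb R^d$. *Markov Process. Related Fields* **10** 217–248.

[9] Durrett, R. (1984). Oriented percolation in two dimensions. *Ann. Probab.* **12** 999–1040.

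[10] Durrett, R. and Liggett, T. M. (1981). The shape of the limit set in Richardson's growth model. *Ann. Probab.* **9** 186–193.

[11] Gouéré, J.-B. (2007). Shape of territories in some competing growth models. *Ann. Appl. Probab.* **17** 1273–1305. arXiv:math/0607226.

[12] Häggström, O. and Pemantle, R. (1998). First passage percolation and a model for competing spatial growth. *J. Appl. Probab.* **35** 683–692.

[13] Hoffman, C. (2008). Geodesics in first passage percolation. *Ann. Appl. Probab.* **18** 1944–1969.

[14] Janjigian, C., Rassoul-Agha, F. and Seppäläinen, T. (2026). Differentiability of the shape function in the planar corner growth model. arXiv:2611.33433.

[15] Kesten, H. (1986). Aspects of first passage percolation. *Lecture Notes in Math.* **1180** 125–264. Springer, Berlin.

[16] Newman, C. M. (1995). A surface view of first-passage percolation. In *Proceedings of the International Congress of Mathematicians (Zürich, 1994)* 1017–1023. Birkhäuser, Basel.

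[17] OpenAI (2026). Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint, github.com/openai/math.

[18] Pimentel, L. P. R. (2007). Multitype shape theorems for first passage percolation models. *Adv. in Appl. Probab.* **39** 53–76.

[19] Talagrand, M. (1995). Concentration of measure and isoperimetric inequalities in product spaces. *Publ. Math. Inst. Hautes Études Sci.* **81** 73–205.

[20] Tessera, R. (2018). Speed of convergence in first passage percolation and geodesicity of the average distance. *Ann. Inst. Henri Poincaré Probab. Stat.* **54** 569–586.
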